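\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,a4wide}
\usepackage[all]{xy}
\usepackage{hyperref}

\title{Higher dimensional transition systems and Wise's power alternative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\swapnumbers
\newtheorem*{thmN}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\X}{\mathcal{X}}
\DeclareMathOperator{\Cay}{Cay}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\begin{abstract}
  Wise asked whether any two elements of a CAT(0) group, or of an
  automatic group, have powers generating a free or an abelian
  subgroup. Leary and Minasyan answered the CAT(0) half negatively,
  with groups that are neither biautomatic nor cocompactly cubulated.
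  We give a negative answer for automatic groups and for cocompactly
  cubulated groups. For every $d\geq 2$, some group acting freely and
  cocompactly on a product of $d$ locally finite trees contains two
  elements $a,b$ such that, for all nonzero $m$ and $n$, the subgroup
  $\langle a^m,b^n\rangle$ contains a direct product of $d$ nonabelian
  free groups and is not residually finite. For $d=2$, a complex with
  one vertex and nine squares suffices. The proof is phrased using the Unique
  intermediate state axiom for two higher dimensional transition
  systems whose states are the elements of a solvable group.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection*{Presentation of the results}

A group satisfies the \emph{power alternative} if for any two elements
$a$ and $b$ there is an integer $n\geq 1$ such that
$\langle a^n,b^n\rangle$ is free or abelian. Wise asked whether this
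holds for CAT(0) groups and for automatic groups
\cite[Question~2.7]{Bestvina}. It holds for hyperbolic groups
\cite{Gromov}. It holds for right-angled Artin groups \cite{Baudisch},
and therefore for the fundamental groups of compact virtually special
cube complexes \cite{HW}. Further classes, among them many Artin
groups, are treated in \cite{Martin} and \cite{HMS} (the second paper
also gives a recent account of the question). In the other direction,
Leary and Minasyan found CAT(0) groups for which the alternative fails
\cite{LM}. Their groups act on the product of a Euclidean plane and a
tree. They are not biautomatic, so by \cite{NR} they act geometrically
on no CAT(0) cube complex. To our knowledge, the question has remained
open for automatic groups and for cocompactly cubulated groups, even
for cocompact lattices in a product of two trees.

The language used here comes from the theory of concurrency. A higher
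dimensional transition system \cite{CS} records which sets of actions
lead from which state to which state, and no cube is part of the data.
Gaucher \cite{Gaucher} isolated the axiom which makes the cubes
reappear: a transition, cut in two in a prescribed way, has a
\emph{unique intermediate state}. He proved that this is an
orthogonality condition, saying that each transition extends to
exactly one cube. In our systems, whose states are the
elements of a group, the axiom amounts to unique factorization, and we
use his theorem to describe the cubes. Let $F_2$ denote the free group of rank two. The
first result answers Wise's question in the cases listed above.

\begin{thmN} (Theorem~\ref{main2} and Corollary~\ref{classes}) The
  group
  \[\Gamma=\langle\, a_0,a_1,a_2,b_0,b_1,b_2 \mid
  a_kb_l=b_{l-k}\,a_{-k-l}\ \hbox{ for } k,l\in\Z/3\,\rangle\]
  acts freely and cocompactly on the product of two trees of valence
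  $6$. In particular it is biautomatic. For all nonzero integers $m$
  and $n$, the subgroup $\langle a_0^m,b_1^n\rangle$ contains
  $F_2\times F_2$ and is not residually finite.
\end{thmN}

So the answer stays negative if ``free or abelian'' is weakened to
``virtually special'', ``linear'' or ``residually finite''.

Here is the mechanism in dimension two. Take two finite subsets
$S_1,S_2$ of a group $G$, generating subgroups $A_1,A_2$. There are
two transition systems with set of states $G$ and actions $1,2$. In
the \emph{step system}, the action $i$ multiplies the state by an
element of $S_i$. In the \emph{run system}, it multiplies the state by
an element of $A_i$. We require unique intermediate states in both.
The step system then supplies the squares of a complex covered by a
product of two trees. The run system controls long rectangles in this
complex, such as the following one, where $u,u'$ are words in
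$S_1^{\pm1}$ and $t,t'\in S_2$:
\[
\xymatrix{
\nu \ar[rrr]^-{u'} &&& \beta\\
\alpha \ar[u]^-{t'} \ar[rrr]_-{u} &&& \alpha \ar[u]_-{t}}
\]
The bottom side is assumed to be a closed run, from $\alpha$ back to
$\alpha$. Both $\nu$ and $\beta$ can then serve as the intermediate
state when one goes from $\alpha$ to $\beta$ by the action $2$
followed by the action $1$. Hence $\nu=\beta$, so $t'=t$ and the top
side is closed too. It follows that the closed runs of the two actions
form two commuting normal subgroups of the fundamental group. If $G$
is solvable, closed runs are so abundant that $\langle a^m,b^n\rangle$
meets both of these subgroups, however large $m$ and $n$ are.

With more actions, one finds that passing to powers need not even
lower the cohomological dimension.

\begin{thmN} (Theorem~\ref{maind}) For every $d\geq 2$, some group
  acting freely and cocompactly on a product of $d$ locally finite
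  trees contains two elements $a,b$ such that, for all nonzero
  integers $m$ and $n$, the subgroup $\langle a^m,b^n\rangle$ contains
  $(F_2)^d$ and is not residually finite.
\end{thmN}

In dimension two, we also determine what happens to an arbitrary pair
of elements of our groups. Exactly one case must be added to the two
cases of Wise, and Theorem~\ref{trichotomy} says when it occurs.

No novelty is claimed for the two-dimensional complexes themselves.
Square complexes covered by a product of trees were studied by Wise
\cite{Wise}, who introduced anti-tori, and by Burger and Mozes
\cite{BM}. Both papers contain examples that are not residually
finite. Such complexes correspond to bireversible automata \cite{GM},
and ours belong to the family of automata generating lamplighter
groups found in \cite{BDR} and \cite{SS}. Automaton groups are used in
\cite{BK} to show that certain square complexes have a fundamental
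group which is not residually finite. Lattices whose squares are given
by a linear map, and their anti-tori, are studied by Caprace and Vast
\cite{CV}. Rattaggi \cite{Rattaggi} found particular anti-tori which
do not generate a free group. What is needed for Wise's question, and
what is proved here, is a statement about \emph{all} powers of one
pair of elements.

\subsection*{Organization of the paper}

Section~\ref{prereq} states the known results that are used.
Section~\ref{families} defines concurrent families of subsets of a
group, together with their step and run systems.
Section~\ref{realization} turns the step system into a cube complex
covered by a product of trees (Theorem~\ref{lattice}).
Section~\ref{closed} deduces from the run system that closed runs form
commuting normal subgroups (Theorem~\ref{normal}).
Section~\ref{antitori} applies this to the subgroup generated by an
anti-torus (Theorem~\ref{criterion}). Section~\ref{example} constructs
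a concurrent family of affine maps and proves the first theorem above.
Section~\ref{higher} proves the second one. Section~\ref{allpairs}
treats arbitrary pairs of elements in dimension two.

\section{Prerequisites}
\label{prereq}

We write $[x,y]=x^{-1}y^{-1}xy$, and $H^{(c)}$ for the $c$-th derived
subgroup of a group $H$. Two elements $x,y$ \emph{have commuting
powers} if $[x^m,y^n]=1$ for some nonzero integers $m,n$. The
cardinality of a set $S$ is denoted by $\#S$.

We use the transition systems of \cite{Gaucher}, each action being its
own label. A \emph{weak higher dimensional transition system} consists
of a set of states, a set of actions, and a set of \emph{transitions}
$(\alpha,\mathbf{u},\beta)$, where $\alpha,\beta$ are states and
$\mathbf{u}$ is a nonempty finite list of actions. For nonempty lists
$\mathbf{u},\mathbf{v}$, call $\nu$ an \emph{intermediate state} of
the transition $(\alpha,\mathbf{uv},\beta)$ for the cut
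$\mathbf{u}|\mathbf{v}$ if $(\alpha,\mathbf{u},\nu)$ and
$(\nu,\mathbf{v},\beta)$ are transitions. Two axioms are imposed.
\begin{itemize}
\item (Multiset axiom) Permuting the list of actions of a transition
  gives a transition.
\item (Coherence axiom) Let $\mathbf{u},\mathbf{v},\mathbf{w}$ be
  nonempty. If $\nu_1$ and $\nu_2$ are intermediate states of a
  transition $(\alpha,\mathbf{uvw},\beta)$ for the cuts
  $\mathbf{u}|\mathbf{vw}$ and $\mathbf{uv}|\mathbf{w}$, then
  $(\nu_1,\mathbf{v},\nu_2)$ is a transition.
\end{itemize}
It is a \emph{higher dimensional transition system} if it also
satisfies the following axiom.
\begin{itemize}
\item (Unique intermediate state axiom) Each transition has exactly
  one intermediate state for each cut.
\end{itemize}
Written out, the half of Gaucher's orthogonality theorem that we need
is as follows.

\begin{thm}[{\cite[Theorem~5.6]{Gaucher}}] \label{ortho} Let
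  $(\alpha,u_1,\dots,u_n,\beta)$ be a transition of a higher
  dimensional transition system. There is a unique family of states
  $(\nu_J)_{J\subset\{1,\dots,n\}}$ such that
  $\nu_\varnothing=\alpha$, $\nu_{\{1,\dots,n\}}=\beta$, and
  $(\nu_J,(u_j)_{j\in J'\setminus J},\nu_{J'})$ is a transition
  whenever $J\subsetneq J'$.
\end{thm}

Products of trees are recognized by the following standard criterion.
See \cite{BM} and \cite{Wise} for $d=2$, and \cite{RSV} for any $d$.

\begin{thm} \label{join} Consider a finite cube complex with one
  vertex. Suppose that its edges are oriented and coloured by
  $1,\dots,d$, with $n_i\geq1$ edges of colour $i$, and that parallel
  edges of a cube have the same colour and orientation. Suppose that
  the link of the vertex is the join of the $d$ discrete sets formed
  by the half-edges of each colour. Then the universal cover is a
  product $T_1\times\dots\times T_d$, where $T_i$ is a tree of valence
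  $2n_i$, and the edges of colour $i$ are those in the direction of
  $T_i$.
\end{thm}

The following elementary facts will be used without reference. In a
free group, two commuting elements are powers of a common element, and
two noncommuting elements generate a copy of $F_2$. A nonabelian
subgroup of a free group has trivial centralizer. A nontrivial normal
subgroup of a nonabelian free group is a nonabelian free group, and so
is not solvable.

An automorphism of a tree which inverts no edge either fixes a vertex
or is \emph{hyperbolic}, that is, translates a unique line called its
axis. If the tree is locally finite, an automorphism fixing a vertex
has a positive power fixing any prescribed vertex. An automorphism
commuting with a hyperbolic one acts on its axis by a translation,
possibly trivial. If two hyperbolic automorphisms $g,h$ have axes with
bounded intersection, then $g^n,h^n$ freely generate a free group for
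large $n$, by the ping-pong lemma. Two noncommuting elements of a
finitely generated free group have axes with bounded intersection in
its Cayley tree.

\section{Concurrent families as higher dimensional transition systems}
\label{families}

\begin{nota} Let $G$ be a group, let $d\geq2$, and let
  $S=(S_1,\dots,S_d)$ be a family of finite nonempty subsets of $G$.
  For $I\subset\{1,\dots,d\}$, let $A_I$ be the subgroup generated by
  the $S_i$ with $i\in I$. Let $A_i=A_{\{i\}}$. \end{nota}

\begin{defn} The family $S$ is {\rm concurrent} if:
\begin{itemize}
\item[(C1)] $S_iS_j=S_jS_i$ for all $i,j$;
\item[(C2)] $A_I\cap A_J=\{1\}$ whenever $I$ and $J$ are disjoint.
\end{itemize}
\end{defn}

From here to the end of Section~\ref{antitori}, $S$ is a concurrent
family. We first check that a square is determined by any one of its
four corners.

\begin{lem} \label{corners} Let $i\neq j$. Let $R_{ij}$ be the set of
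  quadruples $(s,t,t',s')\in S_i\times S_j\times S_j\times S_i$ such
  that $st=t's'$. The four maps $R_{ij}\rightarrow S_i\times S_j$
  given by
  \[(s,t),\qquad (s',t'),\qquad (s,t'),\qquad (s',t)\]
  are bijective. Moreover, $A_iA_j=A_jA_i$.
\end{lem}

\begin{proof} Since $A_i\cap A_j=\{1\}$, multiplication is injective
on $A_i\times A_j$ and on $A_j\times A_i$. So the equation $st=t's'$
shows that each of the pairs $(s,t)$ and $(s',t')$ determines the
other. The equivalent equation $t'^{-1}s=s't^{-1}$ shows the same for
$(s,t')$ and $(s',t)$. Thus the four maps are injective. The first one
is onto by (C1). Hence $\#R_{ij}=\#S_i\cdot\#S_j$, and all four are
bijective.

In particular $S_j^{-1}S_i=S_iS_j^{-1}$. Taking inverses in this
equality and in (C1), we get
$S_i^\epsilon S_j^\eta=S_j^\eta S_i^\epsilon$ for all signs
$\epsilon,\eta$. This implies $A_iA_j=A_jA_i$.
\end{proof}

In classical terms, $A_iA_j$ is a Zappa--Sz\'ep product. By the lemma,
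$A_I$ is the product of the $A_i$ for $i\in I$, in any order.
Likewise, let $S_I$ be the product of the $S_i$ for $i\in I$, in any
order, with $S_\varnothing=\{1\}$.

\begin{defn} Let $P$ stand for $S$ or for $A$. The system $\Cay(P)$
  has set of states $G$ and set of actions $\{1,\dots,d\}$. Its
  transitions are the tuples $(\alpha,i_1,\dots,i_n,\beta)$, with
  $n\geq1$ and with $i_1,\dots,i_n$ distinct, such that
  $\alpha^{-1}\beta\in P_{\{i_1,\dots,i_n\}}$. We call $\Cay(S)$ the
  {\rm step system} and $\Cay(A)$ the {\rm run system}.
\end{defn}

\begin{prop} \label{hdts} The step system and the run system are
  higher dimensional transition systems. They are invariant under left
  multiplication by $G$.
\end{prop}

\begin{proof} The invariance and the Multiset axiom are clear, and we
may treat lists of actions as sets. Let $I,J$ be disjoint and
nonempty, and let $\alpha^{-1}\beta\in P_{I\cup J}$. An intermediate
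state for the cut $I|J$ exists because $P_{I\cup J}=P_IP_J$. If $\nu$
and $\nu'$ are two of them, then
\[\nu^{-1}\nu'=(\alpha^{-1}\nu)^{-1}(\alpha^{-1}\nu')
=(\nu^{-1}\beta)(\nu'^{-1}\beta)^{-1}\in A_I\cap A_J,\]
so $\nu=\nu'$ by (C2).

For the Coherence axiom, let $I,J,L$ be disjoint and nonempty, and
write $\alpha^{-1}\beta=xyz$ with $x\in P_I$, $y\in P_J$, $z\in P_L$.
By uniqueness, the intermediate states for the cuts $I|J\cup L$ and
$I\cup J|L$ are $\nu_1=\alpha x$ and $\nu_2=\alpha xy$. Hence
$\nu_1^{-1}\nu_2\in P_J$.
\end{proof}

Note that in the run system, the intermediate states of the transition
from $1$ to $1$ for the cut $I|J$ are the elements of $A_I\cap A_J$.
So (C2) is precisely the uniqueness of intermediate states for runs.

\section{Geometric realization of a concurrent family}
\label{realization}

Let $I\subset\{1,\dots,d\}$ be nonempty and let $\gamma\in S_I$.
Theorem~\ref{ortho}, applied to the transition from $1$ to $\gamma$ of
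the step system with set of actions $I$, gives a family of states
$(\nu_J)_{J\subset I}$.

\begin{defn} The cube complex $\X(S)$ has one cube $[0,1]^I$ for each
  pair $(I,\gamma)$ with $I\subset\{1,\dots,d\}$ and $\gamma\in S_I$.
  The vertices of this cube are indexed by the subsets of $I$. Its
  face with least vertex $J$ and greatest vertex $J'$ is identified,
  by the map preserving the coordinates in $J'\setminus J$, with the
  cube $(J'\setminus J,\nu_J^{-1}\nu_{J'})$.
\end{defn}

These identifications are compatible with one another. Indeed, by left
invariance and by the uniqueness in Theorem~\ref{ortho}, the family of
states of the cube $(J'\setminus J,\nu_J^{-1}\nu_{J'})$ is
$(\nu_J^{-1}\nu_{J\cup L})_{L\subset J'\setminus J}$.

The complex $\X(S)$ is finite and has one vertex. It has one oriented
edge of colour $i$ for each element of $S_i$. These edges are called
\emph{letters}. Its squares with colours $i<j$ correspond to the
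elements of $R_{ij}$.

\begin{thm} \label{lattice} The universal cover of $\X(S)$ is a
  product $T_1\times\dots\times T_d$, where $T_i$ is a tree of valence
  $2\#S_i$.
\end{thm}

\begin{proof} Fix $I$ and a vertex $J$ of $[0,1]^I$. Reading the
letters on the edges at $J$ of the cube $(I,\gamma)$ defines a map
$S_I\rightarrow\prod_{i\in I}S_i$ to the cartesian product. By
Lemma~\ref{corners}, the letters at one vertex of a cube determine the
letters at each adjacent vertex. So they determine all the letters of
the cube, and hence $\gamma$. The map is therefore injective. The
uniqueness of intermediate states gives $\#S_I=\prod_{i\in I}\#S_i$ by
induction on $\#I$, so the map is bijective.

Thus every set of half-edges of distinct colours is the corner of
exactly one cube, in exactly one way. The link of the vertex is
therefore the join required by Theorem~\ref{join}.
\end{proof}

\begin{nota} Let $\Gamma=\Gamma(S)$ be the fundamental group of
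  $\X(S)$. It is generated by the letters, with the relations
  $st=t's'$ given by the sets $R_{ij}$. Let $\pi:\Gamma\rightarrow G$
  be the homomorphism taking each letter to the corresponding element
  of $G$. Let $\Gamma_I$ be the subgroup generated by the letters
  whose colour is in $I$, and let $\Gamma_i=\Gamma_{\{i\}}$.
\end{nota}

The group $\Gamma$ acts freely on $T_1\times\dots\times T_d$ and
transitively on its vertices. It preserves colours and orientations,
so it acts on each $T_i$ without inverting any edge. Let
$o=(o_1,\dots,o_d)$ be the base vertex. The vertices reached from $o$
by paths with colours in $I$ are those whose $j$-th coordinate is
$o_j$ for all $j\notin I$. So $\Gamma_I$ is the stabilizer of
$(o_j)_{j\notin I}$.

\begin{prop} \label{basic} The following assertions hold.
\begin{enumerate}
\item The group $\Gamma_i$ is free on the letters of colour $i$, and
  $T_i$ is its Cayley tree.
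\item If $I$ and $J$ are disjoint, then $\Gamma_I\cap\Gamma_J=\{1\}$.
\item For $\gamma\in\Gamma$, the group
  $\Gamma_i\cap\gamma\Gamma_i\gamma^{-1}$ has finite index in
  $\Gamma_i$ and in $\gamma\Gamma_i\gamma^{-1}$. In particular, for
  each $a\in\Gamma_i$ there is $M\geq1$ with
  $\gamma^{-1}a^M\gamma\in\Gamma_i$.
\end{enumerate}
\end{prop}

\begin{proof} The copy of $T_i$ through $o$ is a tree covering the
wedge of the edges of colour $i$. This gives (1). An element of
$\Gamma_I\cap\Gamma_J$ fixes $o$, which gives (2). Finally, $\Gamma_i$
and $\gamma\Gamma_i\gamma^{-1}$ are the stabilizers of two vertices of
the connected locally finite complex $\prod_{j\neq i}T_j$. Each of
these vertices has a finite orbit under the stabilizer of the other.
This gives (3).
\end{proof}

\section{The normal subgroups of closed runs}
\label{closed}

\begin{nota} Let $K_i=\Gamma_i\cap\ker\pi$. Its elements are the {\rm
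  closed runs} of the action $i$. \end{nota}

The next lemma is the place where the run system is needed.

\begin{lem} \label{transport} Let $i\neq j$. Let $u\in\Gamma_i$ be
  such that $\pi(u)$ commutes with every element of $S_j$. Then
  $v^{-1}uv\in\Gamma_i$ for all $v\in\Gamma_j$.
\end{lem}

\begin{proof} Since $\pi(v^{-1}uv)=\pi(u)$, induction on the length of
$v$ reduces us to the case $v=t^\epsilon$, where $t$ is a letter of
colour $j$ and $\epsilon=\pm1$. By Lemma~\ref{corners}, the defining
relations allow us to move a letter of colour $j$ across a letter of
colour $i$, whatever their signs. The letters may change, but their
colours and signs do not. Doing this along a word representing $u$
gives
\[u\,t^\epsilon=t'^\epsilon\,u'\]
with $t'$ a letter of colour $j$ and $u'\in\Gamma_i$. Put
$\beta=\pi(ut^\epsilon)$. Then
\[\beta=\pi(t')^\epsilon\,\pi(u')=\pi(t)^\epsilon\,\pi(u).\]
So $\pi(t')^\epsilon$ and $\pi(t)^\epsilon$ are both intermediate
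states of the transition $(1,j,i,\beta)$ of the run system. They are
equal by Proposition~\ref{hdts}. A letter of colour $j$ is determined
by its image in $G$, so $t'=t$. Hence
$t^{-\epsilon}ut^\epsilon=u'\in\Gamma_i$.
\end{proof}

\begin{thm} \label{normal} The following assertions hold.
\begin{enumerate}
\item Each $K_i$ is normal in $\Gamma$, and $K_1,\dots,K_d$ generate
  their direct product.
\item Let $i\neq j$ and $u\in\Gamma_i$. If $\pi(u)$ commutes with
  every element of $S_j$, then $u$ centralizes $K_j$.
\end{enumerate}
\end{thm}

\begin{proof} The group $K_i$ is normal in $\Gamma_i$. By
Lemma~\ref{transport}, it is normalized by $\Gamma_j$ for every
$j\neq i$. So it is normal in $\Gamma$. By
Proposition~\ref{basic}~(2), it meets the product of the other $K_j$
trivially. This proves (1).

Let $u$ be as in (2) and let $v\in K_j$. The commutator
$u^{-1}v^{-1}uv$ lies in $\Gamma_i$ by Lemma~\ref{transport}, and in
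$K_j$ by (1). So it is trivial.
\end{proof}

\section{The subgroup generated by an anti-torus}
\label{antitori}

The following is the algebraic form of a notion due to Wise
\cite{Wise}.

\begin{defn} An {\rm anti-torus} is a pair
  $(a,b)\in\Gamma_i\times\Gamma_j$, with $i\neq j$, such that $a$ and
  $b$ do not have commuting powers. \end{defn}

\begin{lem} \label{noncommuting} Suppose that $a\in\Gamma_i$ and
  $\gamma\in\Gamma$ do not have commuting powers. Let $M\geq1$ be such
  that $\gamma^{-1}a^M\gamma\in\Gamma_i$. Then $a^M$ and
  $\gamma^{-1}a^M\gamma$ generate a nonabelian free group.
\end{lem}

\begin{proof} We have $a\neq1$. If the two elements commuted, there
would be nonzero integers $r,s$ with $\gamma^{-1}a^{Mr}\gamma=a^{Ms}$.
The element $a$ is hyperbolic on $T_i$, and conjugate elements have
the same translation length. So $r=\pm s$. Then $\gamma^2$ would
commute with $a^{Mr}$, contrary to the hypothesis.
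\end{proof}

\begin{lem} \label{centralizer} Let $L$ be a nonabelian subgroup of
  $\Gamma_i$, normalized by an element $a\in\Gamma_i$. If
  $\gamma\in\Gamma$ centralizes $L$, then $\gamma$ commutes with a
  positive power of $a$.
\end{lem}

\begin{proof} Choose $M\geq1$ with
$u=\gamma^{-1}a^M\gamma\in\Gamma_i$. Conjugation by $u$ and
conjugation by $a^M$ agree on $L$. So $a^{-M}u$ is an element of the
free group $\Gamma_i$ which centralizes a nonabelian subgroup. Hence
$u=a^M$.
\end{proof}

The construction of the normal subgroup $N$ in the next proof is the
argument of Caprace, Kropholler, Reid and Wesolek \cite{CKRW} for
closures of commensurated subgroups.

\begin{prop} \label{rf} Suppose that $G$ is solvable, and let
  $i\neq j$. Let $H$ be a finitely generated residually finite
  subgroup of $\Gamma$ such that $L=H\cap K_i$ is nonabelian. Then a
  finite index subgroup of $H\cap\Gamma_j$ centralizes $L$.
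\end{prop}

\begin{proof} Give $H$ its profinite topology, which is Hausdorff by
hypothesis. Let $H_j=H\cap\Gamma_j$, and let $E$ be the closure of
$H_j$ in $H$. Let $g$ run over a finite generating set of $H$, and put
$E_g=E\cap gEg^{-1}$. By Proposition~\ref{basic}~(3), the group
$H_j\cap gH_jg^{-1}$ has finite index in $H_j$ and in $gH_jg^{-1}$.
Taking closures, we see that the closed subgroup $E_g$ has finite
index in $E$ and in $gEg^{-1}$. So the set
\[(E\cup gEg^{-1})\setminus E_g\]
is a finite union of cosets of $E_g$. It is closed and does not
contain $1$. Choose a finite index normal subgroup $U$ of $H$ which is
disjoint from these finitely many sets, and let $N=U\cap E$. For each
generator $g$,
\[gNg^{-1}=U\cap gEg^{-1}=U\cap E_g=N.\]
Hence $N$ is normal in $H$.

Choose $c$ with $G^{(c)}=\{1\}$. Then $H_j^{(c)}\subset K_j$. By
Theorem~\ref{normal}, $H_j^{(c)}$ lies in the centralizer $C$ of $L$
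in $H$. The subgroup $C$ is closed, because the topology is Hausdorff.
By continuity of commutators, $E^{(c)}\subset C$. Therefore
\[(N\cap L)^{(c)}\subset C\cap L=\{1\}.\]
So $N\cap L$ is a solvable normal subgroup of the nonabelian free
group $L$, and it is trivial. Since $N$ and $L$ are both normal in
$H$, they commute. The subgroup $U\cap H_j$ lies in $N$ and has finite
index in $H_j$.
\end{proof}

\begin{thm} \label{criterion} Suppose that $G$ is solvable. Let
  $(a,b)$ be an anti-torus of $\Gamma(S)$. For all nonzero integers
  $m$ and $n$, the group $\langle a^m,b^n\rangle$ contains
  $F_2\times F_2$ and is not residually finite.
\end{thm}

\begin{proof} The pair $(a^m,b^n)$ is again an anti-torus. So it is
enough to consider $H=\langle a,b\rangle$, with $a\in\Gamma_i$ and
$b\in\Gamma_j$. By Proposition~\ref{basic}~(3) and
Lemma~\ref{noncommuting}, $H\cap\Gamma_i$ is a nonabelian free group.
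Its image under $\pi$ is solvable. So its normal subgroup $H\cap K_i$
is nontrivial, and is therefore a nonabelian free group. The same
holds for $H\cap K_j$. By Theorem~\ref{normal}, $H$ contains
\[(H\cap K_i)\times(H\cap K_j),\]
and hence $F_2\times F_2$.

If $H$ were residually finite, a positive power of $b$ would
centralize $H\cap K_i$ by Proposition~\ref{rf}. Since $a$ normalizes
$H\cap K_i$, Lemma~\ref{centralizer} would show that $a$ and $b$ have
commuting powers. This is a contradiction.
\end{proof}

\section{The power alternative fails for a product of two trees}
\label{example}

It remains to find a concurrent family in a solvable group which gives
an anti-torus.

\begin{nota} Let $p$ be an odd prime. Let $V\subset\F_p(X,Y)$ be the
  $\F_p$-vector space consisting of $0$ and the homogeneous rational
  functions of degree $-1$. Let $G_p$ be the group, under composition,
  of the maps
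  \[V\longrightarrow V,\qquad z\longmapsto\lambda z+f,\]
  where $\lambda$ is a nonzero homogeneous rational function of degree
  $0$ and $f\in V$. For $k,l\in\F_p$, define $\sigma_k,\tau_l\in G_p$
  by
  \[\sigma_k(z)=\frac{Yz+k}{X},\qquad
  \tau_l(z)=\frac{(X-Y)z+l}{X+Y}.\]
\end{nota}

Every commutator in $G_p$ is a translation $z\mapsto z+f$, so
$G_p^{(2)}=\{1\}$. A nontrivial translation has order $p$ and has no
fixed point. An element with $\lambda\neq1$ has the unique fixed point
$f/(1-\lambda)$, which is then fixed by every element commuting with
it.

\begin{prop} \label{affine} The following assertions hold.
\begin{enumerate}
\item $\sigma_k\tau_l=\tau_{2k+l}\,\sigma_{-k-l}$ for all
  $k,l\in\F_p$.
\item The sets $S_1=\{\sigma_k\mid k\in\F_p\}$ and
  $S_2=\{\tau_l\mid l\in\F_p\}$ form a concurrent family.
\item The elements $\sigma_0$ and $\tau_1$ do not have commuting
  powers.
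\end{enumerate}
\end{prop}

\begin{proof} We compute
\begin{align*}
\sigma_k\tau_l(z)&=\frac{Y(X-Y)z+kX+(k+l)Y}{X(X+Y)},\\
\tau_{l'}\sigma_{k'}(z)&=\frac{Y(X-Y)z+(k'+l')X-k'Y}{X(X+Y)}.
\end{align*}
These maps are equal if and only if $k'=-k-l$ and $l'=2k+l$. This
proves (1). It also proves (C1), since $(k,l)\mapsto(k',l')$ is a
bijection of $\F_p^2$.

The elements of $A_1$ and of $A_2$ have the respective forms
\[z\mapsto\Big(\frac{Y}{X}\Big)^{r}z+f
\qquad\hbox{and}\qquad
z\mapsto\Big(\frac{X-Y}{X+Y}\Big)^{s}z+g,\]
where $r,s\in\Z$, the denominator of $f\in V$ divides a power of $XY$,
and the denominator of $g\in V$ divides a power of $(X+Y)(X-Y)$.
Indeed, the maps of each form make up a subgroup containing the
generators. Since $p$ is odd, no two of $X$, $Y$, $X+Y$, $X-Y$ are
proportional. So if the two maps are equal, then $r=s=0$ and $f=g$ is
a polynomial. The only polynomial in $V$ is $0$. Hence
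$A_1\cap A_2=\{1\}$, which is (C2).

Every nonzero power of $\sigma_0$ has the unique fixed point $0$.
Every nonzero power of $\tau_1$ has the unique fixed point $1/(2Y)$.
This proves (3).
\end{proof}

\begin{thm} \label{main2} Let $p$ be an odd prime. The group
  \[\Gamma(p)=\langle\, a_k,b_l\ (k,l\in\F_p)\mid
  a_kb_l=b_{2k+l}\,a_{-k-l}\ \hbox{ for }k,l\in\F_p\,\rangle\]
  acts freely and cocompactly on the product of two trees of valence
  $2p$. For all nonzero integers $m$ and $n$, the subgroup
  $\langle a_0^m,b_1^n\rangle$ contains $F_2\times F_2$ and is not
  residually finite.
\end{thm}

\begin{proof} This group is $\Gamma(S)$ for the family of
Proposition~\ref{affine}, with $\pi(a_k)=\sigma_k$ and
$\pi(b_l)=\tau_l$. The first assertion is Theorem~\ref{lattice}. The
pair $(a_0,b_1)$ is an anti-torus by Proposition~\ref{affine}~(3). So
the second assertion is Theorem~\ref{criterion}.
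\end{proof}

For $p=3$, this is the group of the introduction.

\begin{cor} \label{classes} There is a torsion-free group which does
  not satisfy the power alternative, and which is biautomatic,
  systolic, and the fundamental group of a compact nonpositively
  curved square complex.
\end{cor}

\begin{proof} A group containing $F_2\times F_2$ is neither free nor
abelian. So the alternative fails for $\Gamma(3)$. This group is the
fundamental group of a finite square complex covered by a product of
trees, so it is torsion-free. Fundamental groups of compact
nonpositively curved cube complexes are biautomatic \cite{NR}. They
are systolic when the complex is a VH square complex, that is, when
its edges are coloured by two colours which alternate around each
square \cite{EP}.
\end{proof}

The dimension two is the least possible, since a group acting
geometrically on a tree is hyperbolic.

A relation between the powers can be written down explicitly. In
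$\Gamma(3)$, let $x=a_0^n$ and $y=b_1^n$ with $n\geq1$, and let
$M=(3^n)!$. The element $x$ permutes the $3^n$ endpoints of the
positively oriented paths of length $n$ starting from $o_2$. One of
them is $yo_2$. So $y^{-1}x^My$ fixes $o_2$, and
$[x^M,y]\in\Gamma_1$. The image of this commutator in $G_3$ is a
translation, so $[x^M,y]^3\in K_1$. In the same way
$[y^M,x]^3\in K_2$. Hence
\[\boxed{\big[\,[x^M,y]^3,\ [y^M,x]^3\,\big]=1.}\]

\section{Two elements in a product of $d$ trees}
\label{higher}

Let $d\geq2$, and let $p_1,\dots,p_{d-1}$ be distinct odd primes. The
role of the distinct primes is to separate the first $d-1$ actions
from one another.

\begin{nota} Let $G=G_{p_1}\times\dots\times G_{p_{d-1}}$. For $i<d$,
  let $S_i$ be the set of elements of $G$ whose $i$-th coordinate is
  one of the $\sigma_k$ and whose other coordinates are trivial. Let
  $S_d$ be the set of all tuples
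  $(\tau_{l_1},\dots,\tau_{l_{d-1}})$.
\end{nota}

\begin{prop} The family $S=(S_1,\dots,S_d)$ is concurrent. \end{prop}

\begin{proof} For distinct $i,j<d$, the sets $S_i$ and $S_j$ commute
elementwise. The equality $S_iS_d=S_dS_i$ holds coordinate by
coordinate, by Proposition~\ref{affine}. This is (C1).

Let $I,J$ be disjoint. We may suppose that $d\notin I$. Let
$\gamma\in A_I\cap A_J$. Its coordinates outside $I$ are trivial,
because $\gamma\in A_I$. For $i\in I$, its $i$-th coordinate lies in
the group generated by the $\sigma_k$ because $\gamma\in A_I$, and in
the group generated by the $\tau_l$ because $\gamma\in A_J$. So this
coordinate is trivial by Proposition~\ref{affine}. This is (C2).
\end{proof}

For distinct $i,j<d$, the defining relations of $\Gamma(S)$ say that
letters of colour $i$ commute with letters of colour $j$. So
$\Gamma_1,\dots,\Gamma_{d-1}$ generate their direct product, by
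Proposition~\ref{basic}~(2). For $i<d$, let $x_i$ be the letter of
colour $i$ corresponding to $\sigma_0$. Let $a=x_1\cdots x_{d-1}$, and
let $b$ be the letter of colour $d$ corresponding to
$(\tau_1,\dots,\tau_1)$.

\begin{thm} \label{maind} The group $\Gamma(S)$ acts freely and
  cocompactly on a product of $d$ locally finite trees. For all
  nonzero integers $m$ and $n$, the subgroup $\langle a^m,b^n\rangle$
  contains $(F_2)^d$, has cohomological dimension $d$, and is not
  residually finite.
\end{thm}

\begin{proof} The first assertion is Theorem~\ref{lattice}. Put
$g=a^m$, $h=b^n$ and $H=\langle g,h\rangle$. By
Proposition~\ref{affine}~(3), $b$ does not have commuting powers with
$a$, nor with any $x_i$. By Proposition~\ref{basic}~(3), there is
$M\geq1$ such that
\[g^{-1}h^Mg\in\Gamma_d\qquad\hbox{and}\qquad
h^{-1}x_i^{mM}h\in\Gamma_i\ \hbox{ for all }i<d.\]
We prove that $H\cap K_i$ is nonabelian for every $i\leq d$.

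\underline{The case $i=d$}. By Lemma~\ref{noncommuting}, $h^M$ and
$g^{-1}h^Mg$ generate a nonabelian free subgroup of $H\cap\Gamma_d$.
Its second derived subgroup is nonabelian, and it lies in $K_d$
because $G^{(2)}=\{1\}$.

\underline{The case $i<d$}. Let
$D=H\cap(K_1\times\dots\times K_{d-1})$, which is normal in $H$. Let
$D_i$ be its projection to $K_i$. Conjugation by $g$ agrees on $K_i$
with conjugation by $x_i^m$. So $x_i^m$ normalizes both $D_i$ and
$H\cap K_i$.

The group $\langle g^M,h^{-1}g^Mh\rangle$ lies in
$\Gamma_1\times\dots\times\Gamma_{d-1}$, and its second derived
subgroup lies in $D$. Its projection to $\Gamma_i$ is generated by
$x_i^{mM}$ and $h^{-1}x_i^{mM}h$, so it is a nonabelian free group by
Lemma~\ref{noncommuting}. Hence $D_i$ is nonabelian.

Now let $u=[h^M,g]\in H\cap\Gamma_d$. The $j$-th coordinate of
$\pi(u)$ is $[\tau_1^{nM},\sigma_0^m]\in G_{p_j}$. By
Proposition~\ref{affine}~(3) it is a nontrivial translation, so it has
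order $p_j$. Let $w=u^e$, where $e$ is the product of the primes $p_j$
with $j\neq i$. The $i$-th coordinate of $\pi(w)$ is a nontrivial
translation, and its other coordinates are trivial. This has two
consequences.
\begin{itemize}
\item By Theorem~\ref{normal}~(2), $w$ centralizes $K_j$ for all $j<d$
  with $j\neq i$.
\item A nontrivial translation commutes with no nonzero power of
  $\sigma_0$. So $w$ commutes with no nonzero power of $x_i$. By
  Lemma~\ref{centralizer}, $w$ does not centralize $D_i$.
\end{itemize}
Choose $\kappa=\kappa_1\cdots\kappa_{d-1}\in D$, with
$\kappa_j\in K_j$, such that $[w,\kappa_i]\neq1$. Then
\[[w,\kappa]=(w^{-1}\kappa^{-1}w)\,\kappa=[w,\kappa_i]\]
is a nontrivial element of $H\cap K_i$. The group $H\cap K_i$ is
contained in $D_i$ and is normalized by $D$. It is therefore a
nontrivial normal subgroup of the nonabelian free group $D_i$, and so
it is nonabelian.

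\underline{Conclusion}. By Theorem~\ref{normal}, $H$ contains the
direct product of the $d$ nonabelian free groups $H\cap K_i$. In
particular it contains $\Z^d$. It also acts freely on a contractible
complex of dimension $d$. So its cohomological dimension is $d$.

If $H$ were residually finite, a positive power of $h$ would
centralize $H\cap K_1$ by Proposition~\ref{rf}. By
Lemma~\ref{centralizer}, $b$ and $x_1$ would then have commuting
powers, which is false.
\end{proof}

\section{Arbitrary pairs of elements in dimension two}
\label{allpairs}

In this section, $S=(S_1,S_2)$ is a concurrent family in a solvable
group $G$, and $\Gamma=\Gamma(S)$. We first show that anti-tori can be
recognized in $G$.

\begin{prop} \label{reflect} Two elements $a\in\Gamma_1$ and
  $b\in\Gamma_2$ have commuting powers if and only if $\pi(a)$ and
  $\pi(b)$ do.
\end{prop}

\begin{proof} One implication is obvious. For the other, replace $a$
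and $b$ by nonzero powers so that $\pi(a)$ and $\pi(b)$ commute. Then
replace $a$ by a further power so that $b^{-1}ab\in\Gamma_1$. Thus
$b^{-1}ab\in aK_1$. Since $K_1$ is normal in $\Gamma$, we get
$b^{-n}ab^n\in aK_1\subset\Gamma_1$ for all $n\geq0$. As $b$ fixes
$o_1$, all these elements move $o_1$ by the same distance. The group
$\Gamma_1$ acts freely on the locally finite tree $T_1$, so two of
them are equal. Hence $a$ commutes with a positive power of $b$.
\end{proof}

The next lemma is the usual fact that an element which is hyperbolic
on both trees preserves a periodic flat. We include its proof.

\begin{lem} \label{split} Every $g\in\Gamma$ has a positive power of
  the form $g_1g_2$, where $g_1\in\Gamma_1$ and $g_2\in\Gamma_2$
  commute.
\end{lem}

\begin{proof} If $g$ fixes a vertex of one of the trees, then a
positive power of $g$ lies in $\Gamma_1$ or in $\Gamma_2$. Otherwise,
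$g$ has axes $\ell_1\subset T_1$ and $\ell_2\subset T_2$. Fix a vertex
$v$ of $\ell_2$. The element $g$ moves all vertices $\gamma o$ of
$\ell_1\times\{v\}$ by the same distance. So the corresponding
elements $\gamma^{-1}g\gamma$ take finitely many values. Two of them
coincide, say for $\gamma\neq\gamma'$. Then $c=\gamma'\gamma^{-1}$
commutes with $g$, fixes $v$, and translates $\ell_1$ nontrivially.

Choose $N\geq1$ and $r\in\Z$ such that $c^{-r}g^N$ fixes $\ell_1$
pointwise. In the product $g^N=c^r\cdot c^{-r}g^N$, the two factors
commute, the first fixes a vertex of $T_2$, and the second fixes a
vertex of $T_1$. After raising to a further positive power, they fix
$o_2$ and $o_1$ respectively.
\end{proof}

\begin{thm} \label{trichotomy} For $g,h\in\Gamma$, exactly one of the
  following assertions holds.
\begin{enumerate}
\item For some $n\geq1$, the elements $g^n$ and $h^n$ commute.
\item For some $n\geq1$, the elements $g^n$ and $h^n$ freely generate
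  a free group of rank two.
\item For all nonzero $m$ and $n$, the group $\langle g^m,h^n\rangle$
  contains $F_2\times F_2$ and is not residually finite.
\end{enumerate}
The third one holds if and only if, up to exchanging $g$ and $h$, a
positive power of $g$ lies in $\Gamma_1$, a positive power of $h$ lies
in $\Gamma_2$, and $\pi(g)$ and $\pi(h)$ do not have commuting powers.
\end{thm}

\begin{proof} The three assertions are clearly mutually exclusive. If
the last condition of the statement holds, then some powers of $g$ and
$h$ form an anti-torus. Theorem~\ref{criterion} gives (3), because
both properties in (3) pass from a subgroup to any larger group. It
remains to prove that (1) or (2) holds when this condition fails. In
that case, by Proposition~\ref{reflect}, no powers of $g$ and $h$ form
an anti-torus.

After replacing $g$ and $h$ by their $N$-th powers for a suitable $N$,
we have $g=g_1g_2$ and $h=h_1h_2$ as in Lemma~\ref{split}. Suppose
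that $g_1$ and $h_1$ do not commute. Their axes in $T_1$ have bounded
intersection. The element $g_2$ commutes with $g_1$ and fixes a vertex
of $T_1$, so it fixes the axis of $g_1$ pointwise. Hence $g$ is
hyperbolic on $T_1$ with the same axis as $g_1$. The same is true of
$h$ and $h_1$, and (2) follows by ping-pong. The case where $g_2$ and
$h_2$ do not commute is symmetric.

Suppose now that $[g_1,h_1]=[g_2,h_2]=1$. We claim that $g_1$ and
$h_2$ have commuting powers. We may assume that both are nontrivial.
If $g_2\neq1$, then some nonzero power of $h_2$ is a power of $g_2$,
and so commutes with $g_1$. The case $h_1\neq1$ is symmetric. If
$g_2=h_1=1$, then $(g_1,h_2)=(g,h)$, which is not an anti-torus. This
proves the claim. In the same way, $h_1$ and $g_2$ have commuting
powers. So for some $n\geq1$ the four elements
$g_1^n,g_2^n,h_1^n,h_2^n$ commute pairwise, and (1) holds.
\end{proof}

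For the groups $\Gamma(p)$, the condition on $\pi(g)$ and $\pi(h)$ is
easy to test. The linear parts of the elements of $\pi(\Gamma(p))$
form a free abelian group, and translations have finite order. So
$\pi(g)$ and $\pi(h)$ fail to have commuting powers exactly when
neither is a translation and their fixed points are different.

\section{Concluding remarks and perspectives}

The two transition systems play different parts. The step system gives
a cube complex whose universal cover is the same as that of a product
of free groups, and such a product satisfies the power alternative.
The run system gives the commuting normal subgroups $K_i$, which
cannot be seen from the universal cover alone. So even among
torsion-free groups acting geometrically on one fixed CAT(0) square
complex, the alternative can hold for one group and fail for another.

Two questions are not settled by this method. The first is whether the
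power alternative holds for residually finite cocompactly cubulated
groups. Theorem~\ref{criterion} shows that an anti-torus coming from a
solvable group of states never lies in such a group. The arithmetic
lattices considered in \cite{Rattaggi} are a natural test case. The
second, which goes back to \cite{Wise} and \cite{Rattaggi}, is whether
an anti-torus of some cocompact lattice in a product of two trees can
generate a free group. By the same theorem, this never happens in the
lattice of a concurrent family in a solvable group.

\end{document}
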